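\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem*{theor}{Theorem}
\newtheorem*{coro}{Corollary}
\newtheorem{pr}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{notata}{Notation and conventions}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\F{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\newcommand\gp{\mathfrak{p}}
\newcommand\gc{\mathfrak{c}}
\newcommand\cG{\mathcal{G}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cE{\mathcal{E}}
\newcommand\cX{\mathcal{X}}
\newcommand\bH{\mathbf{H}}
\newcommand\bW{\mathbf{W}}
\newcommand\hur{\mathbf{H}^{\mathrm{ur}}}
\newcommand\LT{\mathrm{LT}}
\newcommand\an{^{\mathrm{an}}}
\newcommand\ob{^{-1}}
\newcommand\vp{\varphi}
\newcommand\lr[1]{\langle #1\rangle}
\newcommand\mat[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}
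\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\diag{diag}
\DeclareMathOperator\rec{rec}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\sgn{sgn}

\begin{document}
\title{The Manin constant for Shimura curves: N\'eron models, \'etale covers, and the ordinary locus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the analogue of Manin's conjecture for elliptic curves parametrized by compact Shimura curves. Let $F$ be a totally real field, and let $E$ be an optimal new elliptic quotient of the Jacobian $J$ of a Shimura curve of Eichler level over $F$. The Manin ideal $\gc$ measures the failure of the map between the N\'eron models of $J$ and $E$ to be smooth.

We prove that $\gc$ is not divisible by any unramified prime of residue characteristic $p\ge 7$, whatever the reduction of $E$ is. We also prove that $\gc$ divides an explicit ideal that depends on $F$ only. For $F=\Q$ it divides $2^5\cdot 3^4$; it is trivial if $E$ has no rational isogeny of degree $2$ or $3$ and $E[2]$ is ramified at $2$.

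The main tool is a substitute for the $q$-expansion principle: a $\Z/p^N$-cover of a Shimura curve that splits over one ordinary component extends, at a deeper level, to an \'etale cover of the integral model.
\end{abstract}

\section*{Introduction}

In \cite{CLN} Chi, Liu and Nie proved Manin's conjecture: for an optimal quotient $J_0(N)\to E$ of conductor $N$, the N\'eron differential of $E$ pulls back to the normalized newform, up to sign. At the primes of additive reduction their proof rests on the unbounded denominators theorem of \cite{CDT}, and thus on expansions at a cusp. Over a totally real field the role of $X_0(N)$ is played by Shimura curves, which have no cusps. The present paper deals with Manin's problem for these curves.

The setting is the following. Let $F$ be a totally real field, and let $B$ be a quaternion division algebra over $F$ of discriminant $\mathfrak D$ that splits at exactly one infinite place. Let $U\subset\widehat B^\times$ be the unit group of an Eichler order of level $\mathfrak M$, let $X_U/F$ be the Shimura curve, and let $J$ be its Jacobian. Let $E/F$ be an elliptic curve of conductor $\mathfrak{DM}$, and let $\vp:J\to E$ be a surjection with connected kernel. For the N\'eron models $\cJ,\cE$ we define the {\bf Manin ideal} $\gc$ by
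$$\vp(\Lie\cJ)=\gc\cdot\Lie\cE .$$
Thus $\gp\nmid\gc$ if and only if $\cJ\to\cE$ is smooth over $\gp$. Equivalently, a N\'eron differential of $E$ at $\gp$ pulls back to a primitive vector of the lattice of N\'eron differentials of $J$. For $X_0(N)$ this ideal divides the classical Manin constant, and by \cite{CNS} the two have the same $p$-part for $p\ge5$. So the analogue of Manin's conjecture is the equality $\gc=1$.

Let $\gp$ be a prime of $F$ over $p$, with ramification index $e$ and residue degree $f$.

\begin{theor}[A]
Suppose that $e=1$ and $p\ge 7$, or that $F_\gp=\Q_5$. Then $\gp\nmid\gc$.
\end{theor}

\begin{theor}[B]
For any $\gp$ we have $\ord_\gp\gc\le e(f+2\log_p(ef)+6)$. Moreover, $\ord_\gp\gc\le5$ if $F_\gp=\Q_2$, and $\ord_\gp\gc\le 4$ if $F_\gp=\Q_3$.
\end{theor}

Nothing is assumed here about the reduction of $E$ or the Galois module $E[p]$. Under a condition on this module we can also treat the two smallest primes.

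\begin{theor}[C]
Let $F_\gp=\Q_p$ with $p=2$ or $3$. Suppose that $E[p]$ is irreducible over $F$; for $p=2$ suppose also that it is ramified at $\gp$. Then $\gp\nmid\gc$.
\end{theor}

\begin{coro}
I The ideal $\gc$ divides an explicit ideal that depends only on $F$.

II If $F=\Q$, then $\gc\mid 2^5\cdot3^4$. If in addition $E$ has no rational isogeny of degree $2$ or $3$, and $2$ ramifies in $\Q(E[2])$, then $\gc=1$.
\end{coro}

We do not prove that $\gc=1$ in general. At the ramified primes, and in the cases with $p\le5$ that are left out above, we only obtain a bound. This is already enough to express the Faltings height through the degree of the parametrization. For instance, let $F=\Q$, $\gc=(c)$, and let $\eta$ be the primitive N\'eron differential of $J$ that belongs to $E$. Then $h(E)=\frac12\log(\deg(X_U\to E)/\|\eta\|^2)-\log |c|$, and the last term is absolutely bounded.

Let us compare these results with the earlier ones.

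1. The case where $E$ is semistable at $\gp$ and $e<p-1$ follows from Raynaud's exactness theorem \cite[7.5]{BLR}, just as in \cite{Ma}. For the additive primes we know no previous result on compact Shimura curves, not even for large $p$.

2. For $X_0(N)$, local methods gave the conjecture at the semistable primes \cite{Ce}, and at the additive primes $p>7$ outside the potentially ordinary types II, III, IV \cite{Ed}. They also gave a bound that depends on the set of additive primes \cite{Pa}. Our method is local as well, but it has no exceptional types, and the bound is uniform.

3. From \cite{CLN} we take the plan of dividing $\vp$ by the Manin constant on a formal disc and then playing optimality against the Weil pairing. The unbounded denominators theorem is replaced by Theorem \ref{main}.

The first section recalls Carayol's integral models. In section 2 we compute the action of inertia on the classes that come from the special fibre; it rests on the well known fact that the ordinary locus is induced from a Borel subgroup.

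Section 3 contains Theorem \ref{main}. A diagonal matrix pushes any compact part of the supersingular locus towards one ordinary component. This is familiar from canonical subgroups and from the Hodge--Tate period map \cite{Sc}; we measure it by the length of the tangent space of a finite group scheme. Admissibility of the cohomology does the rest. The theorem can be viewed as a geometric relative of the results of \cite{Pk} on restriction to a Borel subgroup.

In section 4 we treat the semistable primes by means of the results of Bondarko \cite{Bo1}, \cite{Bo2} on generic fibres and tangent spaces of finite flat group schemes. For the additive primes we show that divisibility of $\gc$ forces certain covers to split. Theorems B and C are proved in section 5, and Theorem A in section 6.

\begin{notata}
We fix $\gp$. Let $K=F_\gp$, with ring of integers $O$, uniformizer $\pi$ ($\pi=p$ if $e=1$), and residue field $k\subset\overline\F_p$ of order $q=p^f$. The Teichm\"uller lift of $\lambda\in k$ is $[\lambda]$. Let $\breve K\supset\breve O$ be the completed maximal unramified extension and its ring of integers, and let $C$ be the completion of $\overline K$. The valuation is normalized by $v(p)=1$; we put $\delta=v(\gc)$. The exponent of $\gp$ in the conductor of $E$ is $r$, and $\omega$ is a N\'eron differential of $E$ over $O$. We write $I\subset\Gal_F$ for the inertia group at $\gp$.

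If $\gp\nmid\mathfrak D$, we identify $B_\gp^\times$ with $G=\GL_2(K)$. Let $G_0=\GL_2(O)$, let $G_b=1+\pi^bM_2(O)$ for $b\ge1$, and let $G_b^1=G_b\cap\SL_2(K)$. We put $u(x)=\mat1x01$ and $\bar u(x)=\mat10x1$. The lines $Ke_1,Ke_2\in\PP^1(K)$ are denoted by $\infty,0$.

$H^i(\,\cdot\,)$ is geometric \'etale cohomology with coefficients in $\Lambda=\Z/p^N$; classes of degree one are identified with torsors. $X\an$ is the Berkovich space of $X$ over $C$. A 'group scheme' is finite, flat and commutative.
\end{notata}

\section{Shimura curves: reminder}

In sections 1--3 we assume that $\gp\nmid\mathfrak D$.

\subsection{The tower; congruence classes}

The group $\widehat B^\times$ acts on the right on the tower of the curves $X_V$, for $V$ compact open. So it acts on the left on $\bH^i=\varinjlim_V H^i(X_V)$, and this action commutes with $\Gal_F$. On $\bH^0$ the group $\widehat B^\times$ acts through the reduced norm, and $\Gal_F$ acts through its abelianization. By Shimura's reciprocity law $\sigma\in I$ acts on $\bH^0$ as $\diag(\rec\sigma,1)$. Here $\rec:I\to O^\times$ is the surjection of local class field theory, with a suitable sign. The cyclotomic character on $I$ equals $(N_{K/\Q_p}\circ\rec)^{\pm1}$.

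We call $w\in H^1(X_V)$ a {\bf congruence class} if it maps to zero in $\bH^1$. Such a torsor has a section $s$ over $X_{V'}$ for some open normal $V'\subset V$, and $c_w(\gamma)=\gamma s-s$ is a cocycle $V\to H^0(X_{V'})$.

\begin{lem}\label{cong}
1. The map $w\mapsto c_w\in H^1(V,\bH^0)$ is injective. It is equivariant for $\Gal_F$ and for the normalizer of $V$.

2. Let $\Delta\subset X_{V'}\an$ be a connected analytic domain that is stable under some $\gamma\in V$. If $w$ has a $\gamma$-invariant section over $\Delta$, then $c_w(\gamma)$ vanishes on the geometric component that contains $\Delta$.
\end{lem}
\begin{proof}
1. If $c_w$ is a coboundary, then $s$ can be chosen invariant, and it descends to $X_V=X_{V'}/V$. Equivariance is clear.

2. Over $\Delta$ the invariant section differs from $s$ by a constant.
\end{proof}

\subsection{Integral models}\label{models}

We write $X_{n,H}$ for $X_{G_nH}$, where $H$ is a level away from $\gp$. Unless the contrary is stated, $H$ is sufficiently small with respect to $n$. The following facts are proved in \cite[\S\S 5--10]{Ca1}. For $F=\Q$ they are the quaternionic version of \cite[Ch.~13]{KM}; cf.\ \cite{Bu}.

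\begin{pr}\label{car}
1. $X_{0,H}$ has a smooth proper model $M_{0,H}$ over $O$. The limit of these models over $H$ carries a $\pi$-divisible $O$-module $\cG$ of dimension $1$ and height $2$, which is the universal deformation at each point of the special fibre.

2. The scheme $M_{n,H}$ of Drinfeld bases $\alpha:(\pi^{-n}O/O)^2\to\cG[\pi^n]$ is a regular model of $X_{n,H}$, and $G_0$ acts on it by $\alpha\mapsto\alpha\gamma$. The group $G$ acts by isogenies: if a point $x$ of the tower gives $\cG_x$ and $\alpha:O^2\cong T\cG_x$, then $xg$ gives the module with Tate module $\alpha(gO^2)$ and basis $\alpha g$.

3. Let $n\ge1$, and let $M_{n,H}\to\mathcal M_{n,H}\to\Spec O$ be the Stein factorization. The first map is flat, and it is smooth at the ordinary points. Each of its geometric closed fibres is a reduced union of smooth irreducible curves. These are indexed by $\PP^1(O/\pi^n)$, according to the kernel of $\alpha$ at the ordinary points. Each of them passes through all the supersingular points of the fibre (which exist), and they do not meet elsewhere.
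\end{pr}

Let $\cX_{n,H}$ be the disjoint union of the pullbacks of $M_{n,H}$ along all $s\in\mathcal M_{n,H}(O_{\overline K})$. It is a model of $X_{n,H}\otimes\overline K$, and it descends to a normal scheme over a finite extension of $O$. We denote its special fibre by $Y=Y_{n,H}$. For $z\in\PP^1(K)$ let $Y^z$ be the part of the ordinary locus $Y^{\mathrm{ord}}$ that has index $z\bmod\pi^n$.

A point of $Y$ is a pair $(y,s)$ with $y\in M_{n,H}(\bar k)$. Inertia moves only $s$, so it acts on $Y$ through $\rec$. We write $\lr a$ for the resulting action of $a\in O^\times$ on cohomology.

\begin{lem}\label{congrel}
Let $\gamma\in G_0$ preserve $z$ and act trivially on $K^2/z$. Then $\gamma$ acts on the cohomology of $Y^z$ as $\lr{\det\gamma}$. If $\gamma$ is unipotent, it acts trivially on $Y^z$.
\end{lem}
\begin{proof}
At a point of $Y^z$ we have $\alpha\gamma=\alpha$. Hence $\gamma$ fixes $y$, and it moves $s$ through its determinant.
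\end{proof}

Let $Z^z\subset X_{n,H}\an$ be the tube of $Y^z$, and let $Z=Z^\infty$. These sets are compact. Each geometric component of $X_{n,H}$ contains exactly one connected component of $Z^z$. The latter is a union of open residue discs and of one more point, which lies in the closure of each of them. For large $n'$ an element $g\in G$ maps each component of $Z^{gz}$ of level $n'$ onto a component of $Z^z$ of level $n$, since the map between these connected smooth affinoids is finite.

\subsection{Ordinary residue discs}\label{discs}

Let $(\LT,\oplus)$ be the Lubin--Tate group with $[\pi](X)=\pi X+X^q$; Teichm\"uller elements act on it linearly. We recall the Serre--Tate description of the deformations of $\LT\times K/O$ (see \cite[Appendice]{Ca1}, \cite[Appendix B]{LZZ}). They are parametrized by the points $t_0$ of $\LT$. The $\pi^j$-torsion points that lie over $\pi^{-j}\in K/O$ correspond to the solutions of $[\pi^j]t_j=t_0$, and $\LT[\pi^j]$ acts on them by translation.

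So a residue disc of $Z\subset X_{n,H}\an$ comes from a ring $\breve O[\varpi_n][[t_n]]$. Here the coordinate $t_j$ corresponds to $\alpha(\pi^{-j}e_2)$, and $\varpi_j=\alpha(\pi^{-j}e_1)$ is a primitive $\pi^j$-torsion point of $\LT$. In particular $\varpi_1^{q-1}=-\pi$. For $x\in O$ the matrix $u(x)$ preserves the disc, and acts by
\begin{equation}\label{trans}
t_j\mapsto t_j\oplus[x]_{\LT}\varpi_j .
\end{equation}
The discs of $Z^z$ are obtained from these by the action of $G_0$.

For $0\le j\le r$ let $U^{(j)}$ be the level that agrees with $U$ away from $\gp$, and whose component at $\gp$ is
$$\{\mat abcd\in G_0:\ \pi^j\mid b,\ \pi^{r-j}\mid c\}.$$
Thus $U^{(0)}=U$. This level remembers only the submodules $O\alpha(\pi^{-j}e_2)$ and $O\alpha(\pi^{j-r}e_1)=\LT[\pi^{r-j}]$. Hence for $n\ge r$ the map from a residue disc of $Z$ to $X_{U^{(j)}}$ factors through a $\breve K$-morphism
\begin{equation}\label{disc}
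\Spec\breve O[[t_j]][1/p]\to X_{U^{(j)}}\otimes\breve K .
\end{equation}

\section{Unramified classes}

\subsection{Definition; a criterion}

By proper base change and normality, $H^1(Y_{n,H})=H^1(\cX_{n,H})$ embeds into $H^1(X_{n,H})$.

\begin{defi}
We denote by $\hur\subset\bH^1$ the direct limit of the groups $H^1(Y_{n,H})$.
\end{defi}

This subgroup is stable under $G_0$ and $I$, and $\sigma\in I$ acts on it as $\lr{\rec\sigma}$.

\begin{lem}\label{crit}
Let $n\ge0$. Let $\Sigma\subset Y_{n,H}(\bar k)$ contain all the singular points and meet every irreducible component. If $w\in H^1(X_{n,H})$ is trivial over the tube of each point of $\Sigma$, then $w\in H^1(Y_{n,H})$.
\end{lem}
\begin{proof}
Choose a finite extension of $K$ over which $\cX=\cX_{n,H}$ and the torsor are defined. Let $\mathcal T$ be the normalization of $\cX$ in the torsor; then $\cX=\mathcal T/\Lambda$. Enlarging the field, we may assume that the special fibre of $\mathcal T$ is geometrically reduced \cite{BLR2}. The tubes of its $\bar k$-points are then connected \cite{Bos}. It follows that each $y\in\Sigma$ has $\#\Lambda$ preimages. So $\Lambda$ acts freely on them, and $\mathcal T\to\cX$ is \'etale over a neighbourhood of $y$.

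In particular the map is \'etale in codimension one. Since $\cX$ is regular outside $\Sigma$, purity of the branch locus finishes the proof.
\end{proof}

\subsection{The action of inertia}

\begin{lem}\label{unip}
For $b\ge1$ the group $G_b^1$ is generated by its unipotent elements.
\end{lem}
\begin{proof}
An element of $G_b^1$ with upper left entry $a$ has the form $\bar u(x')\diag(a,a\ob)u(x'')$, where $\pi^b$ divides $x'$ and $x''$. It remains to note that $\mat{1+x}{-x}{x}{1-x}$ is unipotent.
\end{proof}

For a character $\chi:k^\times\to\overline\F_p^\times$ let $\Ind\chi$ be the representation of $\GL_2(k)$ induced from the character $\mat a*0d\mapsto\chi(a/d)$.

\begin{pr}\label{inertia}
1. If $w\in\hur$ is fixed by $G_b$, $b\ge1$, then $\lr aw=w$ for all $a\in1+\pi^bO$.

2. Let $N=1$, and let $w\in\hur\otimes\overline\F_p$ be fixed by $G_1$ and by the centre of $G_0$. Suppose that $\lr{[a]}w=\chi(a)w$ for $a\in k^\times$. Then all the composition factors of the $\GL_2(k)$-module generated by $w$ occur in $\Ind\chi$.
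\end{pr}
\begin{proof}
Put $\bW=\varinjlim H^1_c(Y^{\mathrm{ord}})$ and $\bW_z=\varinjlim H^1_c(Y^z)$. Since $\PP^1(K)$ is compact, an element of $\bW$ is zero if its images in all the $\bW_z$ are. Let $Y^{\mathrm{ss}}$ be the set of supersingular points. There is an exact sequence
$$H^0(Y)\to H^0(Y^{\mathrm{ss}})\to H^1_c(Y^{\mathrm{ord}})\to H^1(Y)\to0 ,$$
and a similar one for the curve $Y^z\cup Y^{\mathrm{ss}}$. By Proposition \ref{car} this curve has the same $H^0$ as $Y$. Hence $\bW\to\hur$ is onto, and its kernel embeds into each $\bW_z$.

Let $\tilde w\in\bW$ be any lift of a class $w$ that is fixed by $G_b$. Let $\gamma\in G_b$ be unipotent, with fixed line $z$. Then $\gamma\tilde w-\tilde w$ lies in the kernel just considered, and it vanishes in $\bW_z$ by Lemma \ref{congrel}. So it is zero. By Lemma \ref{unip}, $\tilde w$ is fixed by $G_b^1$.

1. Put $d=\diag(a,1)\in G_b$. For each $z$ some $G_0$-conjugate $\gamma$ of $d$ satisfies the conditions of Lemma \ref{congrel}. Since $d\ob\gamma\in G_b^1$, we have $\gamma\tilde w=d\tilde w$. So $\lr a\tilde w$ and $d\tilde w$ have the same image in $\bW_z$ for all $z$. Thus $\lr aw=dw=w$.

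2. The operators $\lr{[a]}$ and the scalar matrices $[a]$ have order prime to $p$ and commute with $G_0$. So we can choose $\tilde w$ on which they act by $\chi(a)$ and by $1$, respectively. Let $G'\subset G_0$ consist of the matrices whose determinant is a Teichm\"uller element. Then $G'/G_1^1=\GL_2(k)$, and $\tilde w$ generates a module $\tilde M$ over this group. It maps onto the module generated by $w$.

To $\tilde x\in\tilde M$ we attach the function that sends $g\in G'$ to the image of $g\tilde x$ in $\bW_\infty\otimes\overline\F_p$. This map is injective, because $G'$ is transitive on $\PP^1(K)$. By Lemma \ref{congrel} it takes values in a direct sum of copies of $\Ind\chi$.
\end{proof}

\section{Covers that split over one ordinary component}

\subsection{Formulation}

\begin{theo}\label{main}
Let $w\in H^1(X_{n,H})$ be trivial over $Z$. Then $gw\in\hur$ for all $g\in G$.
\end{theo}

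We fix $n\ge1$ and $H$. In this section we also use the curves $X_{n',H}$ for arbitrary $n'$, but only their generic fibres. They form an \'etale Galois tower over $X_{0,H}$, whose group $\overline G$ is a quotient of $G_0$.

The supersingular locus of $X_{0,H}\an$ is a finite union of open discs. They come from the completed local rings $\breve O[[\theta]]$. For an integer $\nu\ge1$ let $\Omega_\nu$ be the union of the closed subdiscs $v(\theta)\ge1/\nu$. We use the same symbol for the preimage of $\Omega_\nu$ at any level.

\subsection{Tangent spaces near the ordinary locus}

Put $g_l=\diag(1,\pi^{-l})$. It defines a map $X_{n+l,H}\to X_{n,H}$.

\begin{lem}\label{contr}
Let $\mathcal N$ be a neighbourhood of $Z$ in $X_{n,H}\an$, and let $\nu\ge1$. Then $\Omega_\nu g_l\subset\mathcal N$ for all large $l$.
\end{lem}
\begin{proof}
For a nonzero torsion point $P$ of $\cG_x$ let $v(P)$ be the valuation of the ideal along which $P$ meets the zero section. It is positive if and only if $P$ lies in the connected part. For a finite submodule $A$, the sum of $v(P)$ over $P\in A\setminus\{0\}$ is the length of the tangent space of the closure of $A$. In other words, it is the valuation of the derivative of $\cG_x\to\cG_x/A$.

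For $x\in X_{n,H}\an$ put $A_x=O\alpha(\pi^{-n}e_1)$ and
$$h(x)=\sum_{P\in\cG_x[\pi^n]\setminus A_x}v(P).$$
This is the length of the tangent space of $\cG_x[\pi^n]/A_x$. Each term is the valuation of a coherent ideal on $M_{n,H}$ that is trivial on the generic fibre, so $h$ is continuous. Clearly $Z=\{h=0\}$. By compactness it is enough to prove that $h(xg_l)\to0$ uniformly for $x\in\Omega_\nu(C)$.

We lift $x$ to the tower and put $C_j=O\alpha(\pi^{-j}e_2)\subset\cG_x$. The point $xg_l$ gives the module $\cG'=\cG_x/C_l$. Multiplying lattices by $\pi^n$, we identify the isogeny $\cG'/A_{xg_l}\to\cG'/\cG'[\pi^n]$ with $\cG_x/C_{l-n}\to\cG_x/C_l$. Therefore
$$h(xg_l)=\sum_{P\in C_l\setminus C_{l-n}}v(P).$$

Let $\eta=\min(1/\nu,1/e)$. The coefficients of $[\pi]_{\cG_x}$ in degrees less than $q^2$ have valuation at least $\eta$. Hence
$$v(\pi P)\ge\min(v(P)+\eta,\ q^2v(P)).$$
Let $P$ have exact order $\pi^j$. The sequence $v(P),v(\pi P),\dots,v(\pi^{j-1}P)$ increases, and its last term is at most $v(\pi)\le1$. So at most $1/\eta$ of its steps add $\eta$ or more, and each of the other steps multiplies by at least $q^2$. This gives $v(P)\le q^{-2(j-1-1/\eta)}$. Thus $h(xg_l)\le q^l\cdot q^{-2(l-n-1/\eta)}$, which tends to $0$.
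\end{proof}

\subsection{The proof of Theorem \ref{main}}

Let $\mathcal H=\varinjlim_{n'}H^1(X_{n',H})$. The $G_0$-submodules of $\mathcal H$ satisfy the descending chain condition (cf.\ \cite{Em}). Indeed, a finite triangulation of the complex curve $X_{0,H}$ shows that the Pontryagin dual of $\mathcal H$ is a homology group of a complex of finite free $\Lambda[[\overline G]]$-modules, and this ring is Noetherian.

Let $\mathcal H_\nu\subset\mathcal H$ consist of the classes that become trivial over $\Omega_\nu$ at some level. These are $G_0$-submodules, and they decrease. Hence for some $\nu_0$ we have $\mathcal H_{\nu_0}=\bigcap_\nu\mathcal H_\nu$. The intersection is stable under $G$, since $G$ preserves the supersingular locus and every compact subset of this locus lies in some $\Omega_\nu$.

The torsor $w$ is trivial over an open neighbourhood $\mathcal N$ of $Z$. Indeed, its $\#\Lambda$ sheets over $Z$ are disjoint compact sets, so they have disjoint open neighbourhoods that are permuted by $\Lambda$. By Lemma \ref{contr} we get $g_lw\in\mathcal H_{\nu_0}$ for large $l$. Consequently $gw\in\bigcap_\nu\mathcal H_\nu$ for all $g\in G$.

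It remains to prove that any $w'\in\bigcap_\nu\mathcal H_\nu$ lies in $\hur$. We check that a single level works for all $\nu$. Represent $w'$ by a torsor, and regard it as a finite \'etale cover of $X_{0,H}$. Fix a supersingular disc, and a base point in its intersection with $\Omega_1$; let $\Phi$ be the fibre of the cover over this point. The algebraic fundamental group of the $\nu$-th closed subdisc has a closed image
$$\Gamma_\nu\subset\overline G\times\operatorname{Sym}(\Phi).$$
Since $w'\in\mathcal H_\nu$, the projection $\Gamma_\nu\to\overline G$ is injective.

The groups $\Gamma_\nu$ increase. An increasing chain of closed subgroups of a compact $p$-adic analytic group is stationary. To see this, intersect the chain with an open normal pro-$p$ subgroup. The closure of the union is topologically finitely generated \cite{DDMS}, so some member of the chain maps onto its Frattini quotient, and then coincides with it.

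Let $\Gamma$ be the stable value of $\Gamma_\nu$. As $\Gamma\to\overline G$ is injective, for large $n'$ every element of $\Gamma$ that lies over the image of $G_{n'}$ acts trivially on $\Phi$. We take $n'$ suitable for all the supersingular discs. At this level $w'$ is trivial over every $\Omega_\nu$. The sets of trivializations are finite and nonempty, so $w'$ is trivial over the whole supersingular locus of $X_{n',H}$. Now we shrink $H$ and apply Lemma \ref{crit}. \qed

\section{The Manin ideal and splitting of covers}

\subsection{The semistable case}

We need three facts on group schemes of $p$-power order over $O$. Put $s=\lfloor\log_p(pe/(p-1))\rfloor$.

(a) If $\beta$ is a morphism between the generic fibres of two group schemes, then $p^s\beta$ extends over $O$ (\cite{Bo1}; see \cite[Theorem 4.1.2]{Bo2}).

(b) A short exact sequence of connected group schemes gives a short exact sequence of cotangent spaces (this is the dual form of \cite[Proposition 3.1.3]{Bo2}).

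(c) If $e\le p-1$, the generic fibre functor is fully faithful on connected group schemes (Raynaud; see \cite[\S4]{Co}).

\begin{pr}\label{sst}
Let $r\le1$.

1. We have $\delta\le2s$. In particular, $\delta=0$ if $e<p-1$.

2. If $K=\Q_2$ and $E[2]$ is ramified at $\gp$, then $\delta=0$.
\end{pr}
\begin{proof}
The level at $\gp$ is maximal or Iwahori. So $J$ is semistable at $\gp$, by \cite{Ca2} and Grothendieck's criterion. The formal groups $\hat J,\hat E$ of the N\'eron models have finite height. We write $T$ for $p$-adic Tate modules. By the orthogonality theorem \cite{Gr}, the module $TJ/T\hat J$ is unramified. The map $TJ\to TE$ is onto, since $\ker\vp$ is connected. Let $\mathcal I_m$ be the quotient of $\hat J[p^m]$ by the closure of the generic kernel of $\vp$.

1. The finite module $Q=T\hat E/\vp(T\hat J)$ is a subquotient of $TJ/T\hat J$. So it has both an \'etale and a connected model. There are no nonzero maps from the second to the first, and (a) gives $p^sQ=0$. Thus on the generic fibre the endomorphism $p^s$ of $\hat E[p^m]$ factors through $\mathcal I_m$. By (a) again, $p^{2s}$ factors through $\mathcal I_m$ over $O$.

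Now consider the maps of cotangent spaces
$$\omega_\cE/p^m\to\omega_{\mathcal I_m}\to\omega_\cJ/p^m .$$
The kernel of the first one is killed by $p^{2s}$, and the second one is injective by (b). For large $m$ the kernel of the composite is isomorphic to $O/\gc O$.

2. The Galois module $\hat E[2]$ is simple: either it has order $2$, or its three nonzero points have valuation $1/3$. If $T\hat J$ mapped to zero in it, then $E[2]$ would be a quotient of $TJ/T\hat J$, hence unramified. So $\mathcal I_1\to\hat E[2]$ is an isomorphism on the generic fibre. By (c) it is an isomorphism, and by (b) the map $\omega_\cE/2\to\omega_\cJ/2$ is injective.
\end{proof}

This proves Theorems A, B and C for $r\le1$. {\bf From now on $r\ge2$}; thus $\gp\nmid\mathfrak D$, and $E$ has additive reduction at $\gp$.

\subsection{Newvectors}

The group $\widehat B^\times$ acts on the torsion-free group $\Pi=\varinjlim_V\Hom_F(J_V,E)$, where $J_V$ is the Jacobian of $X_V$. The space $\Pi\otimes\Q$ is the automorphic representation attached to $E$ (see \cite[\S3.2]{YZZ}). By \cite{Ca2} its component at $\gp$ has conductor exponent $r$ and trivial central character, so $\vp$ is a newvector at $\gp$.

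Translating $\vp$ by diagonal matrices, we get $\vp_j\in\Pi$ of level $U^{(j)}$ for $0\le j\le r$. All of them have connected kernel and the same Manin ideal. The theory of newvectors gives
\begin{equation}\label{hecke}
\sum_{\lambda\in k}u([\lambda])\vp_1=0,\qquad \mat0\pi{\pi^{r-1}}0\vp_1=\pm\vp_1,\qquad\mat0110\vp_r=\pm\vp_0 .
\end{equation}
The first sum vanishes because it is a vector of level $\pi^{r-1}$.

An element $\psi\in\Pi$ of level $V$ maps each geometric component of $X_V$ to $E$; this map is defined up to a translation. The differential $\psi^*\omega$ and the $\Gal_F$-map $\psi^*:H^1(E)\to H^1(X_V)$ depend on $\psi$ additively and equivariantly. Since the kernels are connected, {\it the maps $\vp_j^*:H^1(E)\to H^1(X_{U^{(j)}})$ are injective}. By the Weil pairing,
\begin{equation}\label{det}
\det(\sigma\mid H^1(E))=N_{K/\Q_p}(\rec\sigma)^{\pm1}\quad\text{for }\sigma\in I .
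\end{equation}

\subsection{Expansions on ordinary discs}

\begin{lem}\label{neron}
Let $R$ be the ring of integers of a finite extension of $\breve K$, and let $A$ be an Abelian variety over $R[1/p]$. Then any point of $A(R[[T]][1/p])$ pulls the N\'eron differentials of $A$ back into $R[[T]]\,dT$.
\end{lem}
\begin{proof}
By the N\'eron--Popescu theorem $R[[T]]$ is a filtered limit of smooth $R$-algebras. So the point extends to an $R[[T]]$-point of the N\'eron model.
\end{proof}

For a function $\ell$ on a disc we denote by $v(\ell)$ the infimum of the valuations of its values. On the open unit disc this is the infimum of the valuations of the coefficients. Put
$$\kappa=\max_{i\ge1}\,(v(i)-i/e).$$
Then $\kappa<\log_pe$, and $\kappa=-1$ if $e=1$.

For $e=1$ and odd $p$ we also put $j_0=(q-1)/(p-1)$. Note that $[\lambda]^{j_0}\in\Z_p$. We choose integers $s_\lambda$ that are $p$-adically very close to $[\lambda]^{-j_0}$, and define
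$$S=\sum_{\lambda\in k^\times}s_\lambda u([\lambda]),\qquad \bar S=\sum_{\lambda\in k^\times}s_\lambda\bar u([\lambda]).$$

\begin{pr}\label{expand}
On each residue disc of $Z$ the following holds.

1. $\vp_1^*\omega$ has a primitive of valuation at least $\delta-f-\kappa$.

2. If $e=1$ and $p$ is odd, then $(S\vp_1)^*\omega$ has a primitive of valuation at least $\delta+1/(p-1)$.
\end{pr}
\begin{proof}
Put $T=t_1$. By (\ref{disc}) and Lemma \ref{neron} we have $\vp_1^*\omega=d\ell(T)$, where $\ell(0)=0$ and $\ell'\in\gc\breve O[[T]]$. Write
$$\ell(T\oplus X)=\ell(T)+\sum_{j\ge1}\ell_j(T)X^j .$$
Differentiating with respect to $X$, we find $v(\ell_j)\ge\delta-v(j)$. By (\ref{trans}), the function $\ell(T\oplus[\lambda]\varpi_1)$ is a primitive of $(u([\lambda])\vp_1)^*\omega$.

1. By (\ref{hecke}) the sum of these functions over $\lambda\in k$ is constant. This sum equals
$$q\,\ell(T)+(q-1)\sum_{i\ge1}\ell_{i(q-1)}(T)(-\pi)^i .$$
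The second term has valuation at least $\delta-\kappa$. Since $\ell(0)=0$, so does $q\ell$.

2. By part 1 we may compute with $[\lambda]^{-j_0}$ in place of $s_\lambda$. We obtain the primitive $(q-1)\sum\ell_j(T)\varpi_1^j$, where $j$ runs over the numbers
$$j=j_0+i(q-1)=j_0(1+i(p-1)),\qquad i\ge0 .$$
Here $v(\varpi_1^j)=i+1/(p-1)$. On the other hand $v(j)\le i$, because $p\nmid j_0$ and $1+i(p-1)\le p^i$.
\end{proof}

\subsection{From differentials to covers}

Let $\log_E$ and $\exp_E$ be normalized by $\omega$. We call $\rho\in\Q$ {\bf admissible} if $\exp_E$ converges on the closed disc $\{v\ge\rho\}$ and embeds it into $E\an$. The image is then a compact subgroup, denoted by $D_\rho$.

Any $\rho\ge1/(p-1)$ is admissible. Indeed, pass to a field over which $E$ is semistable. The base change map of N\'eron models kills the additive identity component of the special fibre. So the new N\'eron differential equals $a\omega$ with $v(a)>0$, and $\exp_E$ is an embedding on the disc $v>1/(p-1)-v(a)$.

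If $K=\Q_p$, then any $\rho>0$ is admissible. This holds because for additive reduction $\log_E$ and $\exp_E$ have coefficients in $\Z_p$ (Honda; see \cite[Lemma 3.3]{CLN}).

\begin{defi}
Let $\rho$ be admissible. We say that $\psi\in\Pi$ is {\bf $\rho$-small at $z$} if it maps each connected component of $Z^z$ into a translate of $D_\rho$.
\end{defi}

By the end of subsection \ref{models} this does not depend on the level, and $g\psi$ is $\rho$-small at $gz$ if and only if $\psi$ is $\rho$-small at $z$.

\begin{lem}\label{small}
Let $\rho$ be admissible.

1. If $\psi^*\omega$ has a primitive $\ell$ with $v(\ell)\ge\rho$ on some disc, then $\psi$ maps this disc into a translate of $D_\rho$. If this holds for all the residue discs of $Z$, then $\psi$ is $\rho$-small at $\infty$.

2. Every class in $H^1(E)$ is trivial over every translate of $D_{\rho+N}$.

3. If $\psi$ is $(\rho+N)$-small at $\infty$, then $(g\psi)^*H^1(E)\subset\hur$ for all $g\in G$.
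\end{lem}
\begin{proof}
1. Up to a translation, $\psi$ agrees with $\exp_E(\ell-\ell(0))$ near the centre, hence on the whole disc. The translates of $D_\rho$ are closed, and any two are equal or disjoint. The residue discs of one component of $Z$ have a common limit point, so they give the same translate.

2. The classes are translation invariant and are killed by the pullback along $[p^N]$. This map induces an isomorphism $D_\rho\to D_{\rho+N}$.

3. Combine part 2 with Theorem \ref{main}.
\end{proof}

\section{The general bound; the primes 2 and 3}

\subsection{Proof of Theorem B}

Let $N=\lfloor\delta-f-\kappa-1/(p-1)\rfloor$. Let $\beta$ be equal to $4$, $3$, $1$ for $p=2$, $p=3$, $p\ge5$ respectively. We claim that
\begin{equation}\label{bound}
N\le\beta+v(ef).
\end{equation}
This gives
$$\delta<f+\kappa+\frac1{p-1}+\beta+v(ef)+1 .$$
The right-hand side is at most $f+2\log_p(ef)+6$. It equals $6$ for $K=\Q_2$ and $9/2$ for $K=\Q_3$. Since $\ord_\gp\gc=e\delta$, the theorem follows from the claim.

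We may assume that $N\ge1$; we take $\Lambda=\Z/p^N$. By Proposition \ref{expand} and Lemma \ref{small}, $\vp_1$ is $(N+1/(p-1))$-small at $\infty$. By the second relation in (\ref{hecke}) the same is true at $0$.

First we prove that $\vp_1^*:H^1(E)\to\bH^1$ is injective. Let $w=\vp_1^*x$ be a congruence class. Suppose that it dies at a level $V'=G_nH$ that is normal in $U^{(1)}$. Let $\Gamma\subset U^{(1)}$ be the subgroup that acts trivially on the set of geometric components of $X_{V'}$; then $U^{(1)}/\Gamma$ acts freely on this set.

Over each component of $Z^\infty$ or $Z^0$ the torsor $w$ has a section pulled back from $E$. It is invariant under any element of $\Gamma$ that preserves this component. By Lemma \ref{cong} the homomorphism $c_w|_\Gamma$ kills all the elements whose $\gp$-component is triangular. These generate $\Gamma$: any element of $\Gamma$ becomes upper triangular at $\gp$ after multiplication by some $\bar u(x')\in\Gamma$. So $c_w|_\Gamma=0$. Since $U^{(1)}/\Gamma$ acts freely on the components, $c_w$ is a coboundary. Thus $w=0$ and $x=0$.

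Now let $j=\lfloor r/2\rfloor$ and $b=\lceil r/2\rceil$. By Lemma \ref{small}, $\vp_j^*$ embeds $H^1(E)$ into $\hur$. The image is fixed by $G_b$. By Proposition \ref{inertia} and (\ref{det}) we obtain
$$N_{K/\Q_p}(a)\equiv1\bmod p^N\quad\text{for all }a\in1+\pi^bO .$$
It is known that $r\le2+3\ord_\gp3+6\ord_\gp2$ (see \cite{LRS}), so $b\le\beta e$. We can therefore take $a=1+p^\beta$. Its norm is $(1+p^\beta)^{ef}$, and we get (\ref{bound}). \qed

\subsection{Proof of Theorem C}

Let $\Lambda=\F_p$ and $M=H^1(E)$. The $\Gal_F$-module $M$ is absolutely irreducible. For $p=3$ this is seen from a complex conjugation. For $p=2$ it holds because $\Q_2$ has no ramified cyclic cubic extension. Hence $M$ has no nonzero map to a module on which $\Gal_F$ acts through an abelian group. In particular, by Lemma \ref{cong} the maps $\vp_j^*:M\to\bH^1$ are nonzero.

Let $\mathcal P$ be the space of $\Gal_F$-maps $M\to\bH^1$ that are fixed by the centre of $G_0$ and have image in $\hur$. It is a smooth $G_0$-module, and its nonzero elements are injective.

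\begin{lem}\label{nop}
$\mathcal P=0$.
\end{lem}
\begin{proof}
Otherwise $\mathcal P$ contains an element $\iota\ne0$ fixed by the pro-$p$ group $G_1$.

If $p=2$, then $O^\times=1+2O$. So $M$ is unramified by Proposition \ref{inertia}, contrary to the assumption.

If $p=3$, then by (\ref{det}) the involution $\lr{-1}$ has eigenvectors $\iota(x_+)$ and $\iota(x_-)$, with eigenvalues $1$ and $-1$. Each of them generates a copy of the $\GL_2(\F_3)$-module generated by $\iota$. By Proposition \ref{inertia}, $\Ind1$ and $(\Ind1)\otimes\det$ have a common composition factor. But their factors are $1,\mathrm{St}$ and $\det,\mathrm{St}\otimes\det$, where $\mathrm{St}$ is the Steinberg module, and these four modules are distinct.
\end{proof}

Suppose that $\delta\ge1$. Since $f+\kappa=0$, Proposition \ref{expand} shows that $\vp_1$ is $1$-small at $\infty$. Diagonal matrices fix $\infty$, so all the $\vp_j$ are $1$-small at $\infty$. Thus on each residue disc of $Z$ the form $\vp_j^*\omega$ has a primitive in $pt_j\breve O[[t_j]]$.

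By (\ref{trans}), the element $\psi=(u(1)-1)\vp_r$ is $(1+v(\varpi_r))$-small at $\infty$. The number $v(\varpi_r)$ is admissible, so $\psi^*\in\mathcal P=0$ by Lemma \ref{small}. Hence $\vp_r^*:M\to\bH^1$ is fixed by $u(1)$ and by $U^{(r)}$, and so by $G_0$. By (\ref{hecke}) the same holds for $\vp_0^*$.

Choose $n\ge r$ and $H$ such that $\vp_0^*M$ is fixed by $G_0$ in $H^1(X_{n,H})$. Let $X'$ be the curve of level $U_\gp H$. Let $A\subset H^1(X')$ consist of the classes that become $G_0$-invariant on $X_{n,H}$. We apply the Hochschild--Serre sequences for the covers of $X_{0,H}$ and of $X'$ by $X_{n,H}$. They show that $A$ modulo the image of $H^1(X_{0,H})$ is an extension of a submodule of $H^2(\,\cdot\,,H^0(X_{n,H}))$ by a quotient of $H^1(\,\cdot\,,H^0(X_{n,H}))$. On both of these $\Gal_F$ acts through an abelian group. Consequently each class $\vp_0^*x\in H^1(X')$ is the pullback of some $w\in H^1(X_{0,H})$.

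As in (\ref{disc}), an ordinary residue disc of $X_{0,H}$ lifts to $X'$. The lift is mapped by $\vp_0$ into a translate of $\exp_E\{v>1\}$. Over this set $[p]$ has a section, since $\exp_E$ converges for $v>0$. So $w$ is trivial over all the ordinary residue discs, and $w\in\hur$ by Lemma \ref{crit}. We obtain $0\ne\vp_0^*\in\mathcal P$, which contradicts Lemma \ref{nop}. \qed

\section{The tame case}

In this section $e=1$, $p\ge5$ and $\Lambda=\F_p$. Then $r=2$, so $\vp_1$ is fixed by $G_1$ and by the diagonal matrices in $G_0$. We denote by $\mathbf e$ the averaging over the diagonal torus of $\GL_2(k)$; its coefficients are $p$-integral. By the uniqueness of the newvector,
\begin{equation}\label{eigen}
\mathbf e\,g\,\vp_1=a(g)\vp_1\qquad\text{for }g\in\GL_2(k),
\end{equation}
where $a(g)\in\Z_{(p)}$. We will compute $a(g)\bmod p$ in two ways.

\subsection{Legendre polynomials}

For $g=\mat abcd$ put $y(g)=bc/\det g$. This function takes all values in $k$. Let $V_m=\operatorname{Sym}^{2m}\otimes\det^{-m}$. The coefficient of $X^mY^m$ in $g(X^mY^m)\in V_m$ equals $L_m(y(g))$, where
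$$L_m(y)=\sum_j\binom mj^2(1+y)^{m-j}y^j=\sum_j\binom mj\binom{m+j}jy^j$$
is the shifted Legendre polynomial.

Let $0\le m\le q-2$ have the $p$-adic digits $m_0,\dots,m_{f-1}$. We call the numbers $\min(m_l,p-1-m_l)$ the {\bf reduced digits} of $m$. By the theorems of Lucas and Kummer, the coefficient of $y^j$ in $L_m$ is prime to $p$ if and only if each digit of $j$ is at most the corresponding reduced digit of $m$. Since $\deg L_m<q$, {\it the function $L_m:k\to k$ determines the reduced digits of $m$}.

\begin{lem}\label{leg}
Let $0\ne w\in\hur\otimes\overline\F_p$ lie in the span of $\vp_1^*H^1(E)$. Suppose that $\lr{[\lambda]}w=\lambda^{-m}w$ for all $\lambda\in k^\times$, where $0\le m\le q-2$. Then $a(g)\equiv L_m(y(g))\bmod p$.
\end{lem}
\begin{proof}
Let $\chi(\lambda)=\lambda^{-m}$. Let $P$ be an irreducible quotient of the $\GL_2(k)$-module generated by $w$. By (\ref{eigen}), $\mathbf eP$ is a line on which $\mathbf eg$ acts by $a(g)$. By Proposition \ref{inertia}, $P$ occurs in $\Ind\chi$.

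If $m=0$, then $P$ is trivial, because $\dim\mathbf e\,\mathrm{St}=2$. So $a\equiv1=L_0$.

If $m>0$, then $\mathbf e\Ind\chi$ is a line, spanned by the function $\mat{a}{b}{c}{d}\mapsto(cd/\det)^m$. This is the image of $X^mY^m$ under the map $V_m\to\Ind\chi$ that is given by evaluation at the bottom row. Since $m<q-1$, the vector $X^mY^m$ spans $\mathbf eV_m$. So $\mathbf eg$ acts on $\mathbf e\Ind\chi$ by $L_m(y(g))$.
\end{proof}

\subsection{The type of the parametrization}

\begin{pr}\label{type}
There exists $\varepsilon\in\{2,3,4,6\}$ with the following properties.

1. $a(g)\equiv L_m(y(g))\bmod p$ for $m=\lfloor q/\varepsilon\rfloor$.

2. All the reduced digits of $m$ are equal to $i=\lfloor p/\varepsilon\rfloor$.

3. If $i\ge1$, then $\mathbf e\,\bar SS\vp_1$ is a multiple of $\vp_1$ by a $p$-adic unit.
\end{pr}
\begin{proof}
1. Let $\tau$ be the representation of $\operatorname{PGL}_2(k)$ over $\Q$ that is generated by $\vp_1$. It is generated by the line $\mathbf e\tau$, hence it is absolutely irreducible, and $a(g)=\operatorname{tr}(\mathbf eg\mid\tau)$. It is nontrivial, since $r>0$. Let $\sgn$ be the quadratic character of the determinant. We have $\mathbf e\sgn=0$ and $\dim\mathbf e\,\mathrm{St}=2$. So $\tau$ is $\mathrm{St}\otimes\sgn$, or a principal series representation, or a cuspidal one. In the first case we put $\varepsilon=2$. In the other cases $\tau$ is attached to a character of a cyclic group of order $q-1$, resp.\ $q+1$. As $\tau$ is rational, this character has order $\varepsilon\in\{3,4,6\}$.

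For a regular semisimple $g$ let $\zeta$ be the Teichm\"uller lift of the ratio of its eigenvalues. In the principal series case the character of $\tau$ is $\zeta^m+\zeta^{-m}$ for split $g$, and $0$ for nonsplit $g$. In the cuspidal case it is $0$ for split $g$, and $-\zeta^{m+1}-\zeta^{-m-1}$ for nonsplit $g$. The Brauer character of $V_m$ is $(\zeta^{m+1}-\zeta^{-m})/(\zeta-1)$. Finally, $\sgn(g)=\pm1$ equals $\zeta^{(q-1)/2}$ for split $g$, and $\zeta^{(q+1)/2}$ for nonsplit $g$. Comparing these values and the dimensions, we see that in the three cases the reduction of $\tau$ has the same composition factors as
$$V_m,\qquad V_m\oplus(\sgn\otimes V_{(q-1)/2-m}),\qquad V_m\oplus(\sgn\otimes V_{(q-3)/2-m}).$$
The operator $\mathbf e$ kills $\sgn\otimes V_{m'}$ for $m'<(q-1)/2$. Hence $a(g)\equiv\operatorname{tr}(\mathbf eg\mid V_m)=L_m(y(g))$.

2. The digits of $m$ are the first $f$ digits of the expansion of $1/\varepsilon$ in base $p$. Since $p\equiv\pm1\bmod\varepsilon$, each of them is $i$ or $p-1-i$.

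3. We have $y(\bar u(\mu)u(\lambda))=\lambda\mu$. So modulo $p$ the multiple equals
$$\sum_{\lambda,\mu\in k^\times}(\lambda\mu)^{-j_0}L_m(\lambda\mu),$$
which is the coefficient of $y^{j_0}$ in $L_m$. All the digits of $j_0$ are equal to $1$, so this coefficient is nonzero.
\end{proof}

Note that $i\ge1$ unless $p=5$ and $\varepsilon=6$.

\subsection{Congruence classes in the image}

\begin{lem}\label{nocong}
Suppose that the conditions of Theorem A hold, and that $\delta\ge1$. Let $w\in\vp_1^*H^1(E)$ be a congruence class. Then $w$ is fixed by $I$. If $i\ge1$, then $w=0$.
\end{lem}
\begin{proof}
We work at the level $V$ that equals $G_1$ at $\gp$ and $U$ elsewhere. Its index in $U^{(1)}$ is prime to $p$, so $H^1(X_{U^{(1)}})$ embeds into $H^1(X_V)$. The restriction of $c_w$ to $G_1^1$ is a homomorphism $\xi_w:G_1^1\to\bH^0$. We prove that $\xi_w=0$.

Let $f>1$; then $p\ge7$ and $i\ge1$. The map $\xi_w$ factors through the Frattini quotient $\mathfrak{sl}_2(k)$ of $G_1^1$. Conjugation by $u(\lambda)$ on $\mathfrak{sl}_2(k)$ is a polynomial of degree $2$ in $\lambda$, and $\xi_w$ is additive. So, after extending scalars to $\overline\F_p$, the function $\lambda\mapsto u([\lambda])\xi_w$ is a linear combination of the monomials $1$, $\lambda^{p^l}$, $\lambda^{2p^l}$ for $0\le l<f$. None of these exponents is congruent to $j_0=1+p+\dots+p^{f-1}$ modulo $q-1$. Hence $\xi_{Sw}=0$, and $\xi_w=0$ by part 3 of Proposition \ref{type}.

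Let $f=1$. Put $L=\breve K(\varpi_1)$, and let $\cJ_L$ be the N\'eron model of $J$ over $O_L$. The trace $\operatorname{Res}_{L/\breve K}J\to J$ extends to the Weil restriction of $\cJ_L$. Therefore any $\eta\in\omega_\cJ$ maps $\Lie\cJ_L$ into the inverse different $\varpi_1^{2-p}O_L$. It follows that $\vp^*\omega\in p\,\omega_\cJ\subset\varpi_1\omega_{\cJ_L}$.

By Lemma \ref{neron}, on a residue disc of any $Z^z$ we have $\vp_1^*\omega\in\varpi_1O_L[[t_1]]\,dt_1$. On the subdisc $v(t_1)\ge1$ this form has a primitive of valuation at least $1+1/(p-1)$, because $j-v(j)\ge1$ for $j\ge1$. By Lemma \ref{small}, $w$ has a section over this subdisc that is pulled back from $E$. In a residue disc of level $n$ the subdisc is given by $v(t_n)\ge p^{1-n}$. So it is connected, and it is stable under the unipotent elements of $G_1$ that fix $z$. Here $z$ and the geometric component are arbitrary. Lemmas \ref{cong} and \ref{unip} give $\xi_w=0$.

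Thus in both cases $c_w$ factors through $V/G_1^1$. Conjugation by $G_0$ is trivial on this quotient, so $G_0$ acts on $c_w$ only through the coefficients $\bH^0$. Hence $\sigma\in I$ acts on $w$ as $\diag(\rec\sigma,1)$, that is, trivially. For the same reason $\SL_2(O)$ fixes $w$. So $Sw=(\sum s_\lambda)w=0$, and for $i\ge1$ Proposition \ref{type} gives $w=0$.
\end{proof}

\subsection{Proof of Theorem A}

Suppose that $\delta\ge1$.

{\it The case $i\ge1$.} By Proposition \ref{expand} and Lemma \ref{small} we have $(S\vp_1)^*H^1(E)\subset\hur$. Since $\hur$ is stable under $G_0$, Proposition \ref{type} gives $\vp_1^*H^1(E)\subset\hur$. By Lemma \ref{nocong} this image has dimension $2$.

Let $\lambda^{-m'}$ and $\lambda^{-m''}$, where $0\le m',m''\le q-2$, be the characters by which the operators $\lr{[\lambda]}$ act on the image. By Lemma \ref{leg} and Proposition \ref{type}, all the reduced digits of $m'$ and $m''$ are equal to $i$. As $p-1$ is even, all their digits are congruent to $i$ modulo $2$.

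The representation is defined over $\F_p$. So raising to the $p$-th power either fixes both characters or interchanges them. This operation shifts the digits cyclically. In the first case each of $m',m''$ has constant digits. In the second case the digits of $m'$ have period two, and those of $m''$ are their shift. In both cases the sum $d=m'_l+m''_l$ does not depend on $l$, and it is even. Thus the determinant of $\lr{[\lambda]}$ is $N_{k/\F_p}(\lambda)^{-d}$, which is always a square in $\F_p^\times$. This contradicts (\ref{det}).

{\it The case $i=0$.} Here $K=\Q_5$. Take a minimal equation $y^2=x^3+a_4x+a_6$; then $5$ divides $a_4$ and $a_6$. Put $t=-x/y$. The equation stays integral after scaling by $5^{1/6}$. Hence the formal group parametrizes the disc $v(t)>-1/6$ in $E\an$, and $D=\{v(t)\ge0\}$ is a subgroup.

We have $\log_E=\sum b_jt^j/j$, where $b_j\in\Z[a_4,a_6]$ is homogeneous of weight $j-1$. So $b_j=0$ for even $j$, and $v(b_j)\ge\lceil(j-1)/6\rceil$. It follows that $\log_E$ is a restricted power series over $\Z_5$, congruent to $t+(b_5/5)t^5$ modulo $5$. Thus it is a finite \'etale homomorphism of $D$ onto the closed unit disc. Its kernel $A\subset E[5]$ has order $1$ or $5$, and by Hensel's lemma $I$ acts trivially on $A$.

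The map $[5]=\exp_E(5\log_E)$ makes $D$ an $A$-torsor over $D_1$. Hence the classes in
$$A^\perp=\Hom(E[5]/A,\F_5)\subset H^1(E)$$
are trivial over all the translates of $D_1$. By part 1 of Proposition \ref{expand}, $\vp_1$ is $1$-small at $\infty$. So Theorem \ref{main} shows that $\vp_1^*$ maps $A^\perp$ into $\hur$.

Choose $\sigma\in I$ with $\rec\sigma=[2]$. By Lemma \ref{nocong}, $\sigma$ acts trivially on the kernel of $A^\perp\to\hur$. By Lemma \ref{leg}, any character $\lambda^{-m'}$ that occurs in the image has reduced digit $0$, so $m'=0$. Hence $\sigma$ acts trivially on the image. It also acts trivially on $H^1(E)/A^\perp=\Hom(A,\F_5)$. Therefore $\det(\sigma\mid H^1(E))=1$, which again contradicts (\ref{det}).

We conclude that $\delta=0$. \qed

\end{document}
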